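\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathfrak d}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\curl}{curl}

\title[The maximal blow-up rate of the Yang-Mills heat flow]{The maximal blow-up rate of the $SU(2)$ Yang-Mills heat flow on $\mathbb R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how fast the curvature of a finite energy solution of the Yang-Mills heat flow on $\R^4\times SU(2)$ can grow as $t\to\infty$. If the energy is less than that of $N+2$ instantons, $N\ge1$, then $\sup|F|$ is at most the $N$-fold exponential of $t^{1+o(1)}$. For every $N$ this bound is attained by a tower of $N+1$ alternating instantons and anti-instantons. We also classify the towers of charge one bubbles: when the initial curvature is in $L^p$ for some $p<2$, they all alternate and have the same explicit rates. No symmetry is assumed.
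\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In dimension four the Yang-Mills energy is invariant under dilations, and a family of connections of bounded energy may concentrate its curvature at points. The possible limits have been understood since the work of Uhlenbeck \cite{U1,U2}. This paper is about the speed at which the concentration can take place along the gradient flow.

We identify $\R^4$ with the quaternions $\mathbb H$, with basis $e_1=1,e_2,e_3,e_4$, and $su(2)$ with $\im\mathbb H$. A connection on $\R^4\times SU(2)$ is an $\im\mathbb H$-valued $1$-form $A$. Its curvature $F_A=dA+A\wedge A$ has a self-dual part $F^+$ and an anti-self-dual part $F^-$. Gauge transformations act by $u\cdot A=uAu^{-1}-du\,u^{-1}$. The Yang-Mills heat flow is
\begin{equation}\label{flow}
\partial_tA=-D_A^*F_A .
\end{equation}
Its basic stationary solutions are the BPST instanton and anti-instanton \cite{BPST},
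$$
B^+=\frac{\im(x\,d\bar x)}{1+|x|^2},\qquad B^-=\frac{\im(\bar x\,dx)}{1+|x|^2}.
$$
We normalize the inner product on $su(2)$ by $|F_{B^\pm}|=(1+|x|^2)^{-2}$ and put
$$
\E(A;\Omega)=\frac6{\pi^2}\int_\Omega|F_A|^2,\qquad \E(A)=\E(A;\R^4),
$$
so that $\E(B^\pm)=1$. A \emph{finite energy solution} is a solution of \eqref{flow} whose initial datum $A_0$ is bounded with all its derivatives and has $\E(A_0)<\infty$.

\medskip
{\bf Long time behavior of the flow.}
Struwe \cite{St} constructed weak solutions in dimension four. Schlatter, Struwe and Tahvildar-Zadeh \cite{SST} showed that equivariant solutions on a ball are global and can concentrate in infinite time. Waldron \cite{W2} excluded finite time singularities in general. In particular, finite energy solutions are global, with bounded curvature on bounded time intervals. For convergence below a sharp energy threshold on $S^4$, see \cite{DW}.

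On $\R^4$, Sire, Wei and Zheng \cite{SWZ} stated the existence of a solution with one bubble concentrating exponentially, and of an $SO(4)$-equivariant solution with a second bubble concentrating doubly exponentially. With Zhou \cite{SWZZ} they studied equivariant solutions whose scale is driven by a slowly decaying tail. This leaves the question of which rates are possible. Our main result gives the upper bound. We write $\exp^{(N)}$ for the $N$-fold iterate of the exponential.

\begin{theorem}\label{t1}
Let $N\ge0$ be an integer and let $A$ be a finite energy solution with $\lim_{t\to\infty}\E(A(t))<N+2$. Then for every $\kappa>0$ and all large $t$,
$$
\|F_{A(t)}\|_{L^\infty}\le\begin{cases}t^\kappa&\text{if }N=0,\\ \exp^{(N)}(t^{1+\kappa})&\text{if }N\ge1.\end{cases}
$$
\end{theorem}

Nothing is assumed about the bubbles. They may have any charge, need not be instantons, and may form at several points.

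\medskip
{\bf Bubble towers.}
Given signs $\sigma_j$, scales $\la_j>0$ and centers $\xi_j\in\R^4$, $0\le j\le N$, set
$$
\ve_j=\frac{\la_j}{\la_{j-1}},\qquad z_j=\frac{\xi_j-\xi_{j-1}}{\la_{j-1}},\qquad b_j=\frac{\la_j^2}{(\la_j^2+|x-\xi_j|^2)^2},
$$
$$
G=\sum_\pm\Big||F^\pm|-\sum_{\sigma_j=\pm}b_j\Big| .
$$
A finite energy solution \emph{forms a tower} if there are fixed signs and continuous $\la_j(t),\xi_j(t)$ such that
\begin{equation}\label{tower}
\ve_j\to0,\qquad z_j=O(1),\qquad \|G\|_{L^2}\to0\qquad\text{as }t\to\infty .
\end{equation}
The next result shows that the number of exponentials and the exponent $1$ in Theorem \ref{t1} are optimal, and that the energy thresholds cannot be raised.

\begin{theorem}\label{t2}
Let $N\ge1$ and $q\in\R^4$. There is a finite energy solution, with $\E(A_0)$ arbitrarily close to $N+1$, that forms a tower with $\sigma_j=(-1)^j$. It converges in $C^\infty_{loc}(\R^4\setminus\{q\})$ to a connection gauge equivalent to $B^+$, and
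\begin{equation}\label{laws}
\begin{gathered}
\la_0\to1,\quad\xi_0\to0,\quad\xi_1\to q,\quad\frac{\dot\la_1}{\la_1}\to-\frac4{(1+|q|^2)^2},\\
z_j\to0,\quad\la_{j-1}^2\frac{\dot\la_j}{\la_j}\to-4\qquad(2\le j\le N).
\end{gathered}
\end{equation}
In particular
\begin{equation}\label{rate}
\|F_{A(t)}\|_{L^\infty}=\exp^{(N)}\Big(\frac{(8+o(1))\,t}{(1+|q|^2)^2}\Big).
\end{equation}
Moreover, there is a $(5N+5)$-parameter family of connections $A^p$ with the following property. For every $1$-form $a$, bounded with all its derivatives, for which $\sum_{n\le4}\sup\langle x\rangle^{3+n}|\partial^na|$ is small enough, one of the data $A^p+a$ gives such a solution.
\end{theorem}

Conversely, these rates are forced. Two consecutive bubbles of opposite sign have a gauge invariant relative rotation $R_j\in SO(3)$, defined in Section \ref{s:par}.

\begin{theorem}\label{t3}
Let $A$ form a tower with $N\ge1$, and let $k$ be the largest index with $\sigma_0=\dots=\sigma_k$. After changing $\la_j$ and $\xi_j$ by $o(\la_j)$, the parameters are smooth and the following holds.
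\begin{enumerate}
\item For $j\le k$ one has $\la_j=t^{o(1)}$.
\item For $j>k$ one has $\sigma_j=-\sigma_{j-1}$, $\tr R_j\to-1$ and
$$
\la_{j-1}^2\dot\la_j/\la_j=-4(1+|z_j|^2)^{-2}+o(1).
$$
If $j\ge k+2$, then $z_j\to0$.
\item If $F_{A_0}\in L^p$ for some $p\in[1,2)$, then $k=0$. After a translation and a dilation, \eqref{laws} holds for some $q$.
\end{enumerate}
\end{theorem}

By part (1), two bubbles of the same sign cannot form a tower with an exponentially small scale. The leading terms displayed in \cite[Theorems 1 and 2]{SWZ} all have the same sign, and those statements control the remainder only away from the blow-up point. They therefore do not describe the solution in the sense of \eqref{tower}, and we use no result of \cite{SWZ}.

In the $SO(4)$-equivariant ansatz the relative rotation is the identity, for which equation \eqref{ode} below makes the inner bubble expand. This agrees with Tribe's theorem \cite{Tr} that $SO(4)$-equivariant solutions on $S^4\times SU(2)$ do not bubble. That paper also records a proposal, from Waldron's thesis, for bubbling under a smaller symmetry group.

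Towers of any height are known for related scalar problems. For the critical heat equation in dimensions at least seven they were constructed, with finite codimensional stability, by del Pino, Musso and Wei \cite{PMW}. Kim and Merle \cite{KM} classified the radial ones. The closest analogue of Theorems \ref{t2} and \ref{t3} is due to Jeong and Kim \cite{JK}, who obtained iterated exponential laws for the $2$-equivariant harmonic map flow and the radial six-dimensional heat equation. Theorem \ref{t3} is limited to nested bubbles of charge one. For other configurations we prove only the upper bound.

\medskip
{\bf The main difficulties and the method.}
The proof of Theorem \ref{t1} builds on the scheme of \cite{W2}. The stress-energy tensor is trace-free, so the second moment of the energy inside a neck changes only through dissipation and a flux. Both are estimated by sharp decay bounds for $F$ and $D_A^*F$. We prove a form of this estimate that can be iterated: to shrink by a fixed factor, the core of a neck $\la\le|x|\le\rho$ needs either a time of order $\rho^2$ or a dissipation of order $1/\log(\rho/\la)$. Applied backwards in time to each inner scale in turn, this costs one exponential for each unit of energy.

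Theorems \ref{t2} and \ref{t3} are proved without fixing a gauge. As in \cite{W1}, we use that $F^+$ and $F^-$ obey separate heat equations. On a bubble of one sign, the curvature of the other sign is bounded by the maximum principle, and a Liouville theorem identifies it. This gives the motion of the bubble. The resulting equations reflect the classical interaction between an instanton and an anti-instanton \cite{CDG,Ta}; see also \cite{WY}. The unstable directions are removed by a degree argument of Wa\.zewski type.

\section{Preliminaries}

\subsection{The evolution equations.}
We write $F=F_A$, $v=\partial_tA$, $\nabla=\nabla_A$, $\Delta_A=\nabla_k\nabla_k$ and $\cH=\partial_t-\Delta$. The symbol $\#$ denotes a bilinear expression with constant coefficients. The cut-off $\chi$ is nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. The \emph{dissipation} on a time interval $I$ is $\int_I\|v\|_{L^2}^2$. The Bianchi identity gives
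\begin{equation}\label{eqs}
\begin{gathered}
v_l=\nabla_kF_{kl}=2\nabla_kF^\pm_{kl},\qquad\nabla_kv_k=0,\\
(\partial_t-\Delta_A)v=F\#v,\qquad(\partial_t-\Delta_A)F^\pm=F^\pm\#F^\pm,
\end{gathered}
\end{equation}
and
\begin{equation}\label{en}
\partial_t|F|^2+2|v|^2=2\partial_k\langle F_{kl},v_l\rangle=2\partial_k\partial_lT_{kl},
\end{equation}
where $T_{kl}=\langle F_{km},F_{lm}\rangle-\frac12\delta_{kl}|F|^2$ is trace-free. We use the following standard facts; see \cite{DK,St,W1,W2}.

\smallskip
(F1) For data in $C_b^\infty$ the Donaldson-De Turck trick gives a unique local solution in $C_b^\infty$, depending continuously on the data. It continues as long as $F$ is bounded. Since $\cH|F|\le C|F|^2$, the conditions $F\in L^p$ and $F=O(|x|^{-3})$ persist, uniformly while time and curvature are bounded.

(F2) The energy is nonincreasing and the total dissipation is finite. Let $0\le\phi\le1$, $|\nabla\phi|\le1/r$ and $H\ge1$. On an interval of length at most $Hr^2$ with dissipation $D\le1$, the integral $\int\phi|F|^2$ changes by at most $C\sqrt{HD}$. Here $C$ depends on the energy.

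(F3) Let $Q=B_r(x)\times[t-r^2,t]$. If the energy in $B_r(x)$ is sufficiently small at all these times, then $r^2|F|\le C$ on the cylinder of half the size. If $r^2|F|\le C$ on $Q$, then at $(x,t)$
$$
r^n|\nabla^nF^\pm|\le C_n\sup_Q|F^\pm|,\qquad r^{3+n}|\nabla^nv|\le C_n\|v\|_{L^2(Q)} .
$$
If $Q$ is truncated at time $0$, the first estimate holds for $n\le3$ with $\sum_{i\le3}r^i\sup_{B_r(x)}|\nabla^iF^\pm(0)|$ added to the supremum, provided these sums are $O(r^{-2})$ for both signs.

(F4) Local bounds on $F$ and its covariant derivatives give subsequential convergence modulo gauge \cite{U2}. A finite energy Yang-Mills connection on $\R^4$ minus a point extends to $S^4$ \cite{U1}. If it is not flat, its energy is at least $1$. This is the topological bound for nonzero charge, and is contained in \cite{GKS} for charge zero. A self-dual or anti-self-dual connection has integer energy. If that energy is $1$, it is a translate of a dilate of $B^\pm$ up to gauge \cite{AHS}.

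\begin{lemma}\label{gap}
Given $\eta,\delta>0$ and a bound for the energy, there are $K,d>0$ such that the following holds if the dissipation on $[t-2r^2,t]$ is at most $d$.
\begin{enumerate}
\item If $\E(A(t);B_r(x))\le1-\eta$, then $r^2|F(x,t)|\le K$.
\item If $\E(A(t);B_{Kr}\setminus B_{r/K})\le1-\eta$, then $r^2|F|\le\delta$ on $\{|x|=r\}\times[t-r^2,t]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $r=1$ and counterexamples with $K\to\infty$, $d\to0$. Let $t'$ be a time at which the conclusion fails. By (F2), compact subsets of $B_1(x)$, respectively of $\R^4\setminus\{0\}$, have energy at most $1-\eta+o(1)$ at time $t'$. By (F2) and (F3), a ball of radius at most $1$ with small energy at time $t'$ carries scale invariant bounds for $F$ and its derivatives, and the rescaled $v$ tends to zero there.

If energy concentrates at a point, rescaling at the smallest scale of concentration gives a nonflat Yang-Mills connection on $\R^4$. Otherwise there is local smooth convergence. This is impossible in case (1), and in case (2) it gives a nonflat Yang-Mills connection on $\R^4\setminus\{0\}$. In every case the limit has energy at most $1-\eta$, contrary to (F4).
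\end{proof}

\subsection{Necks.}
Let $b\ge100a$. We call $[a,b]$ a \emph{$\delta$-neck} at time $t$ if
$$
|x|^2|F(x,t')|\le\delta\qquad\text{for }a/10\le|x|\le10b,\quad t-|x|^2\le t'\le t.
$$
For $r\in[a,b]$, let $f(r,t)$ and $g(r,t)$ be the suprema over $r/2\le|x|\le2r$ of $|x|^2|F|$ and of $|x|^3|v|+|x|^4|\nabla v|$. By (F3),
\begin{equation}\label{gloc}
g(r,t)^2\le C\int_{r/4\le|x|\le4r}\int_{t-|x|^2}^t|v|^2\,dt'\,dx .
\end{equation}
Put
$$
\cK_\gamma h(r)=\int_a^b\min\Big(\frac r{r'},\frac{r'}r\Big)^\gamma h(r')\frac{dr'}{r'},\qquad
\dd(t)=\|v(t)\|_{L^2}^2+\sup_{a\le r\le b}\frac{g(r,t)^2}{r^2}.
$$
Then $\cK_{7/4}\,g\le Cr\,\dd^{1/2}$. Suppose $b\le\sqrt t/100$. By \eqref{gloc} and Fubini's theorem, the integral of $\dd$ over times $t\ge T_0$ is at most $C$ times the dissipation on $[T_0/2,\infty)$, however $a$ and $b$ depend on $t$.

We use the cylinder $\R\times S^3$, with $s=\log|x|$. A prime denotes $\nabla_s$, the operators $d$, $d^*$, $\curl=*d$ are the covariant ones on $S^3$, and $\|\cdot\|$ is the norm of $L^2(S^3)$. For a $1$-form $\alpha$ on $S^3$ one has $|\nabla\alpha|^2\ge\frac12|d\alpha|^2+\frac13|d^*\alpha|^2$. Since the Ricci curvature of $S^3$ is $2$, the Bochner formula gives
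\begin{equation}\label{boch}
\|d\alpha\|^2+\tfrac43\|d^*\alpha\|^2\ge\Big(4-C\sup_{|x|=e^s}|x|^2|F|\Big)\|\alpha\|^2 .
\end{equation}
We write $u=|x|^2v=p\,ds+w$, with $w$ tangential. The cylindrical norm of $u$ is $|x|^3|v|$.

\begin{lemma}\label{ell}
There is $\delta_0>0$ such that on a $\delta_0$-neck, with $f_a=\sup_{[a,10a]}f$ and $f_b=\sup_{[b/10,b]}f$,
\begin{align}
f&\le C\big[f_a(a/r)^2+f_b(r/b)^2+\cK_2(f^2+g)\big],\label{n1}\\
f&\le C\big[f_a(a/r)^{7/4}+f_b(r/b)^{7/4}+\cK_{7/4}\,g\big].\label{n2}
\end{align}
\end{lemma}
\begin{proof}
Write $F=ds\wedge\alpha+*\beta$. The Bianchi identity and the definition of $v$ read
$$
\beta'=\curl\alpha,\qquad d^*\beta=0,\qquad\alpha'=\curl\beta+w,\qquad d^*\alpha=p .
$$
Hence $(\alpha,\beta)''=\curl^2(\alpha,\beta)+O(f^2+g)$, and $\|d^*\alpha\|^2=\langle\alpha,dp\rangle\le Cg\|\alpha\|$. By \eqref{boch}, $y=\|(\alpha,\beta)\|$ satisfies $y''\ge4y-C(f^2+g)$ where $y>0$. The maximum principle gives \eqref{n1} with $y$ on the left. The mean value inequality for $\Delta|F|\ge-C|F|^2-C|\nabla v|$ replaces $y$ by $f$. Finally, $f^2\le\delta_0f$ and $\cK_2\cK_{7/4}\le C\cK_{7/4}$, so iteration gives \eqref{n2}.
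\end{proof}

\section{Proof of the main theorem}

\subsection{The second moment inside a neck.}
The following estimate is proved in Section \ref{s:key}. In its statement the origin of time is arbitrary.

\begin{prop}\label{key}
If $\delta_0$ is small enough, then for all $E,H\ge1$ and $\theta>0$ there are $r_0,\nu>0$ with the following property. Let the energy be at most $E$, let $T\le H\rho^2$, and let $[1,\rho]$ be a $\delta_0$-neck at each $t\in[0,T]$. Suppose that
$$
f\le\nu\ \text{ on }[\rho/10,\rho]\times[0,T],\qquad\log\rho\int_0^T\dd\,dt\le\nu^2 .
$$
Then
$$
\int_{B_1}|x|^2|F(0)|^2\le\int_{B_{r_0}}|x|^2|F(T)|^2+\theta .
$$
\end{prop}

\subsection{One unit of energy.}
Fix a finite energy solution.

\begin{prop}\label{step}
Let $\kappa,\eta\in(0,\frac1{10})$ and $m\ge3\eta$. There is $K_*$ such that, for every sufficiently large $T_0$, there is $S_0$ with the following property. Let $t_*\ge T_0+1$, and let $\rho(t)$ be either $\sqrt t/100$ or a constant in $(0,1]$. Suppose that
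$$
S:=\int_{T_0}^{t_*}\rho^{-2}dt\ge S_0,
$$
and that for $t\in[T_0,t_*]$ every ball of radius $K_*\rho(t)$ has energy at most $m+1-4\eta$. Then at time $t_*$ every ball of radius $e^{-\kappa S}$ has energy less than $m$.
\end{prop}

\begin{proof}
The constants are chosen in the order
$$
\delta,\quad K,\quad\theta,\quad\Theta,\quad H,\quad(r_0,\nu),\quad K_*,\quad T_0,\quad S_0 .
$$
The dissipation $d$ on $[T_0/2,\infty)$ is as small as we like when $T_0$ is large.

Suppose that a ball of radius $\mu_0=e^{-\kappa S}$, centered at $0$ say, has energy at least $m$ at time $t_*$. Let $\mu_i=\Theta^i\mu_0$ for $i\le n=\lfloor\kappa S/(2\log\Theta)\rfloor$. Then $\mu_i\le e^{-\kappa S/2}$. Since $\rho\ge S^{-1/2}$, the ratio $\mu_i/\rho$ is exponentially small in $S$. Let $t_i$ be the smallest time in $[T_0,t_*]$ such that
$$
\E(A(t);B_{\mu_i})\ge m-2\eta\qquad\text{on }[t_i,t_*].
$$
Then $t_i\le t_{i-1}$. Since $F(T_0)$ is bounded, $t_n>T_0$ for $S_0$ large. So equality holds at $t=t_i$ for each $i\le n$.

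{\bf Step 1}. For $t\in[t_i,t_*]$, the annulus $B_{K_*\rho}\setminus B_{\mu_i}$ has energy at most $1-2\eta$. By Lemma \ref{gap} there is $K=K(\delta,\eta)$ such that $[a,\rho(t)]$ is a $\delta$-neck, where $a=K\mu_i$. For $K_*$ large, the same lemma gives $f\le\nu$ on $[\rho(t_i)/10,\rho(t_i)]$. By \eqref{n2}, Young's inequality and \eqref{gloc},
$$
\E(A(t);B_\rho\setminus B_a)\le C\int_a^\rho f^2\frac{dr}r\le C(\delta^2+d)\le\frac\eta2 .
$$
This fixes $\delta\le\delta_0$.

{\bf Step 2}. Little energy enters through the neck. Let $R=\sqrt{a\rho(t)}$. By \eqref{en} and \eqref{n2},
$$
\frac d{dt}\int\chi(|x|/R)|F|^2\le CR^{-2}f(R,t)^2\le C\rho^{-2}(a/\rho)^{3/4}+C\dd .
$$
The integral of the right side over $[t_i,t_*]$ is at most $CS\sup(a/\rho)^{3/4}+Cd$, which is small. Hence $\E(A(t_i);B_\rho)\ge m-\eta$. By Step 1, the annulus $B_a\setminus B_{\mu_i}$ has energy at least $\eta/2$ at time $t_i$. Therefore
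\begin{equation}\label{low}
a^{-2}\int_{B_a}|x|^2|F(t_i)|^2\ge3\theta,\qquad\theta:=\frac{\eta}{6K^2}.
\end{equation}

{\bf Step 3}. Let $i\ge1$. At time $t_{i-1}$ the neck extends down to $a/\Theta$. By \eqref{n2} and \eqref{gloc},
\begin{equation}\label{up}
a^{-2}\int_{B_{r_0a}}|x|^2|F(t_{i-1})|^2\le C\Theta^{-2}+Cr_0^2\big[(r_0a/\rho)^{7/2}+d\big]\le\theta .
\end{equation}
Here $\Theta$ is fixed by $C\Theta^{-2}\le\theta/2$, independently of $r_0$.

Put $H=8\kappa^{-1}\log\Theta$. If $\int_{t_i}^{t_{i-1}}\rho^{-2}\le H$, then $t_{i-1}-t_i\le H'\rho(t_i)^2$ with $H'$ depending only on $H$. Let $r_0,\nu$ be given by Proposition \ref{key} for $H'$ and $\theta$. By \eqref{low} and \eqref{up}, its conclusion fails for the rescaled neck $[1,\rho(t_i)/a]$ on $[t_i,t_{i-1}]$. Since $\log(\rho/a)\le3S$, it follows that
$$
\int_{t_i}^{t_{i-1}}\rho^{-2}dt\ge H\qquad\text{or}\qquad\int_{t_i}^{t_{i-1}}\dd\,dt\ge\frac{\nu^2}{3S}.
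$$
Summing over $i$ gives $n\le S/H+CSd\,\nu^{-2}\le\kappa S/(4\log\Theta)$. For $S_0$ large this contradicts the definition of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}.}
We may assume $\kappa<\frac1{10}$. Put $m_j=N+1-j-(4(N-j)+1)\eta$, so that $m_{j-1}=m_j+1-4\eta$ and $m_N=1-\eta$. Choose $\eta$ so small that $\E(A(t))\le m_{-1}$ for large $t$.

Apply Proposition \ref{step} with $\rho=\sqrt t/100$, $m=m_0$ and $10^{-4}\kappa$ in place of $\kappa$. For large $t$, every ball of radius $\rho_0(t)=t^{-\kappa}$ has energy less than $m_0$.

Suppose that $j<N$ and that balls of radius $\rho_j(t)$ have energy less than $m_j$ for large $t$, with $\rho_j$ decreasing. Apply Proposition \ref{step} with $m=m_{j+1}$ and the constant $\rho=\rho_j(t_*)/K_*$. We obtain the same statement for $m_{j+1}$ and
$$
\rho_{j+1}(t)=\exp\big(-Ct\,\rho_j(t)^{-2}\big).
$$
At $j=N$, Lemma \ref{gap}(1) gives $\|F(t)\|_{L^\infty}\le C\rho_N^{-2}$. For large $t$ this is at most $t^{3\kappa}$ if $N=0$, and at most $\exp^{(N)}(t^{1+3\kappa})$ if $N\ge1$. Since $\kappa$ is arbitrary, the theorem follows. \qed

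\section{Proof of Proposition \ref{key}}\label{s:key}

Put $L=\log\rho$ and $\mathcal D=\int_0^T\dd$, so that $\mathcal DL\le\nu^2\le1$. For large $\tau\le T$, let $D=D(\tau)$ be the dissipation on $[\tau/4,\tau]$, and put
$$
\varrho=r/\sqrt\tau,\qquad b=c\sqrt\tau,
$$
where $c\le H^{-1/2}$ is small. Thus $b\le\rho$. Constants may depend on $E$, $H$ and $c$, unless they are called absolute.

\subsection{The sharp decay of $D_A^*F$.}
The scalar maximum principle would give the decay $r^{-2}$ for $v$. The constraint $\nabla_kv_k=0$ improves it to $r^{-3}$.

\begin{lemma}\label{vdecay}
For $1\le r\le b$,
$$
\|g(r,\cdot)\|_{L^2(3\tau/4,\tau)}\le CD^{1/2}\big(1+\sqrt\tau\varrho^{5/2}\big),\qquad g(r,\tau)\le CD^{1/2}\big(r^{-1}+\varrho^{3/2}\big).
$$
\end{lemma}

\begin{proof}
{\bf Step 1}. Let $\epsilon(r)$ be the supremum of $r^2|F|+r^3|\nabla F|$ on $\{|x|=r\}\times[\tau/2,\tau]$. By (F3), $\epsilon\le C\delta_0$. Put $z=\curl w$. We claim that
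\begin{equation}\label{sys}
\begin{gathered}
p'=d^*w,\qquad r^2\partial_tp=p''-2p'-d^*dp+O(\epsilon g),\\
r^2\partial_tz=z''-4z'+4z-\curl^2z+O(\epsilon g),\qquad dd^*z=O(\epsilon g).
\end{gathered}
\end{equation}
The first equation is $\nabla_kv_k=0$. It implies $\Delta_A(x\cdot v)=x\cdot\Delta_Av$, which gives the second because $p=r^2\,x\cdot v$.

For the third, write $v=\tilde p\,ds+\tilde w$, with $\tilde w=e^{-2s}w$. The tangential part of $\partial_tv=-D_A^*D_Av+F\#v$ is
$$
r^2\partial_t\tilde w=(\tilde w'-d\tilde p)'-\curl^2\tilde w+r^2F\#v .
$$
Apply $\curl$. Its commutators with $\partial_t$ and $\nabla_s$, and the operator $\curl d$, are multiplications by $v$ and $F$. Multiplying by $e^{2s}$ gives the third equation. The last one holds because $d^*\curl$ is multiplication by $F$.

{\bf Step 2}. Let $\sigma=t/\tau-\frac12$ and $[\![\,\cdot\,]\!]^2=\int_{\tau/2}^\tau\sigma^4\|\cdot\|^2dt$. Define the following functions of $s=\log r$:
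$$
y_1=[\![p]\!],\quad y_2=[\![z]\!],\quad y_3=[\![u]\!],\quad Y=\|\sigma^2g\|_{L^2(\tau/2,\tau)}+r\varrho^2D^{1/2}.
$$
Then $y_i\le CY$. By \eqref{gloc}, both $\|g\|_{L^2(\tau/2,\tau)}$ and $Y$ are at most $CrD^{1/2}$.

Integrating by parts in $t$ and using $\varrho^2\sigma\le\varrho\sigma^2+\varrho^3$, we get
$$
\int_{\tau/2}^\tau\sigma^4\langle r^2\partial_tp,p\rangle\ge-2\varrho^2\int_{\tau/2}^\tau\sigma^3\|p\|^2\ge-C\varrho\,Yy_1,
$$
and likewise for $z$ and $u$. Pair the equations \eqref{sys} with $p$ and $z$, and use \eqref{boch} with $\|d^*z\|^2=\langle z,dd^*z\rangle$. For $y_3$, use the heat equation \eqref{eqs} for the Cartesian components of $r^3v$. With $h=C(\epsilon+\varrho)Y$ we find, wherever the $y_i$ are positive,
\begin{equation}\label{odes}
y_1''-2y_1'\ge-h,\qquad y_2''-4y_2'\ge-h,\qquad y_3''-4y_3'+3y_3\ge-h .
\end{equation}
The same computation gives
\begin{equation}\label{cacc}
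\tfrac12(y_1^2)''-(y_1^2)'\ge[\![p']\!]^2-hy_1 .
\end{equation}

If $t-16r^2\le t'\le t$, then $\sigma(t)^2\le2\sigma(t')_+^2+C\varrho^4$. So \eqref{gloc} yields
\begin{equation}\label{rec1}
Y(s)\le C\|y_3\|_{L^2(s-2,s+2)}+Cr\varrho^2D^{1/2}.
\end{equation}
By \eqref{boch} and $p'=d^*w$ we have $y_3\le C(y_1+y_2+[\![p']\!])$. Integrating \eqref{cacc} against a cut-off therefore gives
\begin{equation}\label{rec2}
Y(s)\le C\sup_{|s'-s|\le3}(y_1+y_2+h)+Cr\varrho^2D^{1/2}.
\end{equation}

{\bf Step 3}. Let $s_b=\log b$, let $l$ be a large absolute constant, and let $3\le s\le s_b-l-3$. The homogeneous solutions for the first two inequalities in \eqref{odes} are $1,e^{2s}$ and $1,e^{4s}$. The maximum principle on $[0,s+l]$ gives, for $|s'-s|\le3$,
$$
(y_1+y_2)(s')\le CY(0)+Ce^{-2l}Y(s+l)+C\int_0^{s+l}h .
$$
For the third inequality they are $e^s,e^{3s}$. On $[s,s_b]$ this gives
$$
y_3(s')\le Ce^{s'-s}Y(s)+Ce^{3(s'-s_b)}Y(s_b)+C\int_s^{s_b}\min\big(e^{s'-s''},e^{3(s'-s'')}\big)h(s'')\,ds''.
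$$
Use this bound and \eqref{rec1} to estimate $Y(s+l)$, and insert the result in \eqref{rec2}. Then $Y(s)$ reappears on the right with the factor $Ce^{-l}$, and can be absorbed. Hence
\begin{equation}\label{main}
\begin{aligned}
Y(s)\le{}&CD^{1/2}\big(1+\sqrt\tau\varrho^3\big)\\
&+C'\int_0^{s_b}\min\big(1,e^{3(s-s')}\big)h(s')\,ds'+C'\sup_{|s'-s|\le3}h ,
\end{aligned}
\end{equation}
where $C'$ and the constant in $h$ are absolute. For the remaining $s\in[0,s_b]$, the bound $Y\le CrD^{1/2}$ shows that the first term suffices.

{\bf Step 4}. We use \eqref{main} twice. The operator acting on $h$ maps $r^\alpha$ to $O(r^\alpha)$ if $0<\alpha<3$, and to $O(1)$ if $\alpha<0$. Since $\epsilon+\varrho\le C\delta_0+c$ is small, absorption in a weighted supremum norm gives
\begin{equation}\label{pass1}
Y\le CD^{1/2}\big(r^{1/4}+\sqrt\tau\varrho^{5/2}\big).
\end{equation}
By \eqref{gloc}, $g(r,\tau)\le Cr^{-1}\sup_{[r/4,4r]}Y$ away from the ends of $[1,b]$, and $g\le CD^{1/2}$ near them. So $g(r,\tau)\le C(r^{-3/4}+\varrho^{3/2})$. By \eqref{n2} on $[1,b]$, the function $f(r,\tau)$ obeys the same bound.

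This holds for every large $\tau$, so (F3) gives $\epsilon\le C(r^{-3/4}+\varrho)$. With \eqref{pass1},
$$
h\le CD^{1/2}\big(r^{-1/2}+r^{5/4}\tau^{-1/2}+\sqrt\tau\varrho^{5/2}\big).
$$
Insert this in \eqref{main} and use $r^{5/4}\tau^{-1/2}\le1+\sqrt\tau\varrho^{5/2}$. We get $Y\le CD^{1/2}(1+\sqrt\tau\varrho^{5/2})$, and both assertions follow.
\end{proof}

\subsection{The flux.}
Take $\tau=t$ in the notation above, and put $\omega(t)=\sup_{[b/10,b]}f(\cdot,t)+D(t)^{1/2}$. Lemma \ref{vdecay} and \eqref{n2} on $[1,b]$ give
\begin{equation}\label{f1}
f\le C\big(r^{-7/4}+D^{1/2}r^{-1}+\omega\varrho^{3/2}\big).
\end{equation}
Insert the square of this bound in \eqref{n1}. Since $D\log r\le1$,
\begin{equation}\label{f2}
f\le C\big(r^{-2}+\omega\varrho^2+\cK_2\,g\big)\qquad\text{on }[1,b].
\end{equation}
On the other hand, \eqref{n2} on the whole neck $[1,\rho]$ gives
\begin{equation}\label{om}
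\omega^2\le C\big(t^{-7/4}+\nu^2(t/\rho^2)^{7/4}+t\,\dd(t)+D(t)\big).
\end{equation}

Let $\tau_0$ be large, and suppose first that $T>\tau_0$. Define
$$
\vartheta=t^{-1/10}+\frac\nu L+\frac{\nu\sqrt t}\rho,\qquad R=\Big(\frac t\vartheta\Big)^{1/4},\qquad M(t)=\int|x|^2\chi(|x|/R)|F|^2 .
$$
For $t\ge\tau_0$ we have $2\le R\le t^{11/40}\le b/4$ and $|\dot R|\le CR/t$. As $T_{kl}$ is trace-free, \eqref{en} gives
\begin{equation}\label{Mdot}
\dot M\ge-2\int_{B_{2R}}|x|^2|v|^2-Cf(R,t)^2 .
\end{equation}

We integrate over $[\tau_0,T]$. By \eqref{om} and $\log T\le CL$, the first two terms of \eqref{f2} contribute at most
$$
C\int_{\tau_0}^T\Big(\vartheta+\frac{\omega^2}\vartheta\Big)\frac{dt}t\le C\Big(\tau_0^{-1/10}+\nu+\frac{\mathcal DL}\nu\Big)\le C\big(\tau_0^{-1/10}+\nu\big).
$$
On an interval $[3\tau/4,\tau]$ the radius $R$ varies by a bounded factor. Lemma \ref{vdecay} and Minkowski's inequality give
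$$
\int_{3\tau/4}^\tau\Big[(\cK_2\,g)(R,t)^2+\int_{B_{2R}}|x|^2|v|^2\Big]dt\le CD(\tau)\Big(L+\frac{R^4}\tau\Big)\le\frac{CD(\tau)L}\nu .
$$
The sum over $\tau=(3/4)^iT\ge\tau_0$ is at most $C\nu$. Thus
$$
M(\tau_0)\le M(T)+C\big(\tau_0^{-1/10}+\nu\big).
$$

By \eqref{f1}, the part of $M(T)$ that comes from $|x|\ge r_0$ is at most
$$
C\big(r_0^{-3/2}+\mathcal DL+R^5T^{-3/2}\big)\le C\big(r_0^{-3/2}+\nu^2+\tau_0^{-1/8}\big).
$$
By (F2), the integral $\int|x|^2\chi(|x|)|F|^2$ changes by at most $C\sqrt{\tau_0}\,\nu$ on $[0,\min(T,\tau_0)]$. This compares $M(\tau_0)$ with the moment at time $0$, and it also covers the case $T\le\tau_0$. Choosing $\tau_0$ and $r_0$ large, and then $\nu$ small, proves Proposition \ref{key}. \qed

\section{The blow-up rate of a tower}

\subsection{The parameters.}\label{s:par}
Put $r_j=|x-\xi_j|$ and $\ell=\min_j(\la_j+r_j)$. Let $Z$ be a bound for the $|z_j|$, and let $s_0=Z+3$. We normalize the parameters by the five conditions
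\begin{equation}\label{five}
\la_j^2|F|(\xi_j+\la_jy)=(1+s_0^2)^{-2},\qquad y\in\{\pm s_0e_1,s_0e_2,s_0e_3,s_0e_4\}.
\end{equation}
At $B^\pm$ their linearization is a multiple of $(1-s_0^2)\,\delta\la-2y\cdot\delta\xi$, which is invertible.

Next we define the relative rotation. Write
$$
F^+(X,Y)=2M^+\im(X\bar Y),\qquad F^-(X,Y)=2M^-\im(\bar XY),
$$
where $M^\pm(x)$ are endomorphisms of $\im\mathbb H$. For $B^\pm$ one has $M^\pm=(1+|x|^2)^{-2}\,\mathrm{Id}$. Where $\det M^\pm>0$, let $O^\pm\in SO(3)$ be the orthogonal polar factor. It is a frame of the adjoint bundle.

Suppose $\sigma_j\ne\sigma_{j-1}$. Let $e(s)$ be the parallel transport of $O^{\sigma_j}(\xi_j+s_0\la_j)$ along the line $\xi_j+s$, $s\in\R$. Let $\Pi_j\in SO(3)$ be the parallel transport of $B^{\sigma_{j-1}}$ along the segment from $z_j$ to $z_j+1$. Set
$$
R_j=\Pi_j^{-1}\,O^{\sigma_{j-1}}(\xi_j+\la_{j-1})^{-1}\,e(\la_{j-1}).
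$$
This is gauge invariant. Write $R_j=\Ad\zeta_j$ with a unit quaternion $\zeta_j$, continuous in $t$, and let $\gamma_j$ be the real part of $\zeta_j$. Then $\tr R_j=4\gamma_j^2-1$.

We work in one of two settings. In both, \eqref{five} holds and
\begin{equation}\label{T}
\ve_j\le\delta,\qquad\la_j(|\dot\la_j|+|\dot\xi_j|)\le\delta,\qquad\|G\|_{L^2}+\sup\ell^2G\le\delta .
\end{equation}

\emph{Setting} (a). These conditions hold on $[0,T]$, the signs are $\sigma_j=(-1)^j$, and at $t=0$
\begin{equation}\label{I}
\begin{aligned}
\ell^n|\nabla^nF^\pm|&\le C_1\sum_{\sigma_j=\pm}b_j&&(n\le3),\\
r_j|\nabla F^{\sigma_{j-1}}|&\le C_1\la_{j-1}^{-2}\Big(\frac{\la_j}{r_j}+\frac{r_j}{\la_{j-1}}\Big)&&(s_0\la_j\le r_j\le\la_{j-1}).
\end{aligned}
\end{equation}

\emph{Setting} (b). The solution forms a tower, and all statements refer to large $t$. In Section \ref{s:class} we check that $\la_0=o(\sqrt t)$ and that \eqref{T} holds with $\delta=o(1)$, the supremum being taken over $\ell^2\le t/4$.

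Constants depend on $N,Z,C_1$, and $\delta$ is chosen last. By \eqref{T}, $\ell^2|F|\le C$. By (F3) and interpolation, $|F|$ is $C^1$-close to $b_j$ near the five points, after rescaling. Differentiating \eqref{five} thus gives, for either sign,
\begin{equation}\label{speed}
|\dot\la_j|+|\dot\xi_j|\le C\la_j^3\max|\nabla v|\le C\la_j^3\max|\nabla^2F^\pm|,
\end{equation}
with maxima over the five points. We call an index $j\ge1$ \emph{controlled} if
$$
|\dot\la_j|+|\dot\xi_j|\le\frac{C\la_j}{\la_{j-1}^2},\qquad r_j^2|F|\le C\Big[\Big(\frac{\la_j}{r_j}\Big)^{1/2}+\Big(\frac{r_j}{\la_{j-1}}\Big)^{1/2}\Big]\ \text{ for }s_0\la_j\le r_j\le\la_{j-1}.
$$

\subsection{Two comparison lemmas.}
Let $P$ be $F^+$ or $F^-$. Wherever the quantities are nonzero,
\begin{equation}\label{sub}
\begin{gathered}
\cH|P|\le C_0|P|^2,\qquad\cH|\nabla P|\le C_0|F||\nabla P|,\\
\cH|P|^{2/3}\le C_0\big(|P|+|v|^2|P|^{-2}\big)|P|^{2/3}.
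\end{gathered}
\end{equation}
The first inequality follows from \eqref{eqs}. So does the second, by the identity
$$
(\partial_t-\Delta_A)\nabla_lP=\nabla_l(\partial_t-\Delta_A)P-2[F_{kl},\nabla_kP].
$$
The third uses a refined Kato inequality, as in \cite{Ra}. Take the first coordinate along $\nabla|P|$. The relation $2\nabla_kP_{kl}=v_l$ expresses each of the three components of $\nabla_1P$ through two transverse derivatives and a component of $v$, and no transverse derivative occurs twice. So $|\nabla_1P|^2\le3\sum_{k>1}|\nabla_kP|^2+C|v|^2$. Hence $|\nabla P|^2\ge\frac43|\nabla|P||^2-C|v|^2$, which gives the claim.

For the first lemma, fix $k\le N$ and a constant $\La>0$, and put $\vartheta=\la_k/\La$. If $k<N$, assume that $k+1$ is controlled and $\ve_{k+1}\le(2\vartheta)^{50}$, and set
$$
\Phi=\vartheta^3\La^{-2}(\la_k/r_{k+1})^{7/4},\qquad\mathcal O=\{r_{k+1}^2<\la_k\la_{k+1}\}.
$$
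If $k=N$, set $\Phi=0$ and $\mathcal O=\emptyset$. Outside $\mathcal O$ we have $r_{k+1}^2\Phi\ge\vartheta^5\ve_{k+1}^{1/8}\gg\ve_{k+1}^{1/4}$. Hence $|F|\le\Phi$ on $\partial\mathcal O$, and $C_1\sum_{j>k}b_j\le\Phi$ outside $\mathcal O$. Also, $\sum_{j>k}b_j$ has $L^2$ norm $O(\ve_{k+1})$ outside $\mathcal O$.

\begin{lemma}\label{c1}
There is $c_0>0$ with the following property. Let $m,\tau>0$ with $m\tau\le c_0$, let $t-t_0\le\tau$, and suppose $\vartheta\le c_0\min(1,m\La^4/\tau)$ on $[t_0,t]$. Let $U$ be $\R^4$, or a continuously moving ball with $|P|\le m$ on $\partial U$. Let $n$ be the $L^2(U\setminus\mathcal O)$ norm of $(|P|-m-\Phi)_+$ at time $t_0$. If $n\le c_0$, then at time $t$
$$
|P|\le2m+\Phi+\frac{Cn}{t-t_0}\qquad\text{on }U\setminus\mathcal O .
$$
\end{lemma}
\begin{proof}
Write $r=r_{k+1}$. We have $-\Delta\Phi=\frac7{16}r^{-2}\Phi$ and $|\partial_t\Phi|\le C\delta(\la_k^{-2}+\la_k^{-1}r^{-1})\Phi$. For $r\le\la_k$ we have $r^2\Phi\le\vartheta^5$, and for $r\ge\la_k$ we have $\Phi\le\vartheta^3\La^{-2}$. Therefore
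\begin{equation}\label{Phi}
\cH\Phi-4C_0\Phi^2\ge-C\vartheta\La^{-4}\mathbf 1_{\{r\ge\la_k\}} .
\end{equation}
It follows that $\Psi=m(1+(t'-t_0)/\tau)+\Phi$ satisfies $\cH\Psi\ge2C_0\Psi^2$ for $t'\in[t_0,t]$.

Extend $w=(|P|-\Psi)_+$ by zero outside $U\setminus\mathcal O$. It is continuous, and $\cH w\le2C_0w^2$ where $w>0$. Now use the small data argument of \cite{We}. Let $X(t')$ be the supremum over $[t_0,t']$ of $(t''-t_0)^{1/3}\|w\|_{L^3}+(t''-t_0)\|w\|_{L^\infty}$. Duhamel's inequality gives $X\le Cn+CX^2$. Since $X$ is continuous and $X(t_0)=0$, we get $X\le Cn$.
\end{proof}

\begin{lemma}\label{c2}
Let $\alpha\in\{1,\frac43\}$, $0<a<b\le\infty$, $r=|x|$ and $W=(a/r)^{1/3}+(r/b)^{1/3}$. Suppose that $0\le r^\alpha u\le1$ on $\{a\le r\le b\}\times[0,\tau]$, and that $\cH u\le u/(4r^2)$ wherever $r^\alpha u>W$. If $\tau=b^2$, or if $r^\alpha u\le W$ at time $0$, then $r^\alpha u\le2W$ at time $\tau$.
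\end{lemma}
\begin{proof}
For radial $\Psi>0$ and $\beta=-r\Psi_r/\Psi$ one has $-r^2\Delta\Psi=(\beta(2-\beta)+r\beta_r)\Psi$. The two terms of $r^{-\alpha}W$ have constant $\beta\in[\frac23,\frac53]$. For $\Psi=r^{-\alpha}(r^2/(r^2+t))^{1/6}$, the function $\beta\in[\frac23,\frac43]$ is nondecreasing in $r$, and $r^2\partial_t\Psi\ge-\Psi/6$. So all three functions satisfy $\cH\Psi\ge\Psi/(4r^2)$. Compare $u$ with their sum in the first case, and with $r^{-\alpha}W$ in the second.
\end{proof}

\subsection{Estimates for a block.}
A \emph{block} is a maximal string $l+1,\dots,k$ of indices with the same sign, where $l\ge0$. In setting (a) every block has one element. We put $P=F^{\sigma_l}$, $\La=\la_l$, $\la=\la_{l+1}$ and $r=r_{l+1}$. In the rest of this section we assume that
\begin{equation}\label{inner}
k=N,\qquad\text{or}\qquad k+1\text{ is controlled and }\ve_{k+1}\le(\la_k/\la_l)^{50}.
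\end{equation}

\begin{prop}\label{block}
One has $|P|\le C\La^{-2}+\Phi$ on $\{r\le\La\}\setminus\mathcal O$, and $|\dot\la_j|+|\dot\xi_j|\le C\la_j\La^{-2}$ for $l<j\le k$. The index $l+1$ is controlled, and
\begin{equation}\label{grad}
r|\nabla P|\le C\La^{-2}\big[(\la/r)^{1/3}+(r/\La)^{1/3}\big]\qquad\text{for }s_0\la\le r\le\La .
\end{equation}
\end{prop}
\begin{proof}
Fix $t$ and freeze $\La=\la_l(t)$. Apply Lemma \ref{c1} with $U=\{r\le\La\}$, $m=C_2\La^{-2}$, $\tau=c_0/m$ and $t_0=\max(0,t-\tau)$. On $[t_0,t]$ the scale $\la_l$ varies by a factor less than $2$. For $C_2$ large, \eqref{T} gives $|P|\le m$ on $\partial U$ and $n\le C\delta$. If $t_0=0$, then $n=0$ by \eqref{I}. This proves the bound on $P$. The bound on the speeds follows from \eqref{speed} and (F3).

Fix $\delta'=1/(8C_0)$, and then a large $K$. During a time $2\La^2/K^2$ before $t$, the parameters $\la_{l+1},\xi_{l+1}$ change by at most $CK^{-2}\la$. We freeze them as well. We apply Lemma \ref{c2} with $a=K\la$ and $b=\La/K$ on the interval $[\max(0,t-b^2),t]$. In this region, \eqref{T}, the bound on $P$ and (F3) give
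$$
r^2|F|\le C(K^{-2}+\delta)\le\delta',\qquad r|v|\le Cr|\nabla P|\le C\La^{-2},
$$
with $C$ independent of $K$.

First take $\alpha=1$ and $u=\La^2|\nabla P|/C$, with $C$ large. The hypotheses hold by \eqref{sub} and \eqref{I}, and we obtain \eqref{grad}.

Next take $\alpha=\frac43$ and $u=(|P'|/\delta')^{2/3}$, where $P'=F^{\sigma_{l+1}}$. Where $r^{4/3}u>W$ we have $r^2|P'|\ge\delta'(r/b)^{1/2}$, while $r^3|v|\le CK^{-2}(r/b)^2$. So $r|v|/|P'|\le CK^{-2}/\delta'$, and \eqref{sub} gives $\cH u\le u/(4r^2)$ for $K$ large. At time $0$, \eqref{I} gives $r^2|F|\le CK^{-2}W^{3/2}$. Lemma \ref{c2} now bounds $P'$ as required for $l+1$ to be controlled, and $r^2|P|\le C(r/\La)^2$.

In the ranges $s_0\la\le r\le a$ and $b\le r\le\La$, both estimates follow directly from the bounds on $F$ and $P$ and from (F3).
\end{proof}

\subsection{The reduced equations.}
Along a sequence of solutions and times, we say that \emph{bubble $j$ converges} if $\la_jA(\xi_j+\la_jy,t)$ converges modulo gauge to $B^{\sigma_j}$ in $C^3_{loc}$, away from the limit of $z_{j+1}$. Below, $\xi,z,R,\zeta,\gamma$ carry the index $l+1$, and $\beta=(1+|z|^2)^{-2}$.

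\begin{prop}\label{red}
Consider a sequence along which all $\ve_j\to0$ and bubbles $l$ and $l+1$ converge. Then $|\dot R|\le C\La^{-2}$. If also $t/\la^2\to\infty$, then
\begin{equation}\label{ode}
\begin{gathered}
\La^2\frac{\dot\la}\la=4\beta(4\gamma^2-1)+o(1),\qquad\La^2\frac{\dot\xi}\la=o(1),\\
\La^2\dot\gamma=16\beta\gamma(1-\gamma^2)+o(1),\qquad\La^2\dot z_{l+2}=4\beta(1-4\gamma^2)z_{l+2}+o(1),
\end{gathered}
\end{equation}
where the last equation is present if $l+2\le N$. Moreover $\La^2|P|(\xi+\la y)=\beta|y|^2/(1+|y|^2)+o(1)$, locally uniformly away from the limit of $z_{l+2}$.
\end{prop}

\begin{proof}
Using the reflection $x\mapsto\bar x$, assume $P=F^+$. We pass to subsequences freely.

{\bf Step 1}. Let $Y(s)\in su(2)$ be defined by $\nabla_te=\ad(Y)e$, where $\nabla_t$ is the covariant derivative along $t\mapsto(\xi(t)+s,t)$. By Proposition \ref{block} and (F3), $|Y(s_0\la)|\le C\La^{-2}$. Since $e$ is parallel in $s$, commuting $\nabla_s$ and $\nabla_t$ gives $|\nabla_sY|\le C(|v|+|\dot\xi||F|)$.

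As bubble $l$ converges to a Yang-Mills connection, $\La^3|v|+\La^4|\nabla v|\to0$ at that scale. So $\La(|\dot\la_l|+|\dot\xi_l|)\to0$ by \eqref{speed}. Hence $\dot\Pi_{l+1}$ and the covariant time derivative of $O^+(\xi+\La)$ are $o(\La^{-2})$. By \eqref{grad}, for each fixed $s\ge s_0$,
$$
\La^2\int_{s\la}^{\La/s}\big(|v|+|\dot\xi||F|\big)\le Cs^{-1/3},\qquad\La^2\int_{\La/s}^{\La}\big(|v|+|\dot\xi||F|\big)\to0 .
$$
Since $R^{-1}\dot R=\ad(\bar\zeta\dot\zeta)$, we obtain
\begin{equation}\label{rot}
\La^2\bar\zeta\dot\zeta=\La^2(e^{-1}Y)(s\la)+O(s^{-1/3})+o(1).
\end{equation}
In particular $|\dot R|\le C\La^{-2}$.

{\bf Step 2}. Now let $t/\la^2\to\infty$, and rescale the flow parabolically by $\la$ about $(\xi,t)$. By Proposition \ref{block}, the rescaled $v$ is locally $O(\ve_{l+1}^2)$. So the flows converge, backwards in time, to the static connection $B^-$. We put it in the singular gauge $S$ of the Appendix.

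The forms $\La^2P$ converge, away from one point, to a bounded self-dual form $\omega$ with $\partial_t\omega=\Delta_S\omega$ for $t\le0$. For large $|y|$, \eqref{grad} and (F3) give $|\nabla\omega|\le C|y|^{-4/3}$ and $|\partial_t\omega|\le C|y|^{-2}$. Since $|S|\le C|y|^{-3}$, the form $\omega$ tends at infinity to a constant form $\omega_M$, which does not depend on time.

With $h=|y|^2/(1+|y|^2)$, the form $h\omega_M$ is harmonic by Lemma \ref{comp}. So $|\omega-h\omega_M|$ is an ancient subsolution of the heat equation, bounded by $C\langle y\rangle^{-1/3}$. A point is removable for bounded subsolutions. Comparison with the heat flow of $\langle y\rangle^{-1/3}$, started at a time tending to $-\infty$, gives $\omega=h\omega_M$.

To find $M$, consider the matrix $\La^2e^{-1}M^+$ along the line $\xi+\R$. By \eqref{grad}, it varies by $O(s^{-1/3})$ between the parameters $s\la$ and $\La/s$. At the first it tends to $h(s)M$. At the second it equals $\beta R^{-1}+O(1/s)+o(1)$, by the convergence of bubble $l$ and the definition of $R$. Hence $M=\lim\beta\Ad\bar\zeta$. This also proves the last assertion of the proposition.

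{\bf Step 3}. By \eqref{eqs}, the rescaled $v$ divided by $\ve_{l+1}^2$ converges in $C^1_{loc}$ to $V_l=2\nabla_k(h\omega_M)_{kl}$. The quantities $\La^2\dot\la/\la$, $\La^2\dot\xi/\la$ and $\La^2(e^{-1}Y)(s\la)$ are gauge invariant. They depend linearly on this velocity and continuously on the connection. Their limits can therefore be computed on any curve through $S$ with velocity $V$.

By Lemma \ref{comp}, one such curve is $\tau\mapsto e^{4\tau h\mathbf m}\cdot S_{1+4\tau\tr M}$. Along it the scale is $1+4\tau\tr M$, the center is $0$, and $e(s)=\Ad e^{4\tau h(s)\mathbf m}$. This gives the first two equations of \eqref{ode}. Letting $s\to\infty$ in \eqref{rot} gives
$$
\La^2\bar\zeta\dot\zeta=4\mathbf m+o(1)=-16\beta\gamma\im\zeta+o(1).
$$
Multiply by $\zeta$ and take real parts to get the third equation.

Finally,
$$
\dot z_{l+2}=-\frac{\dot\la}\la z_{l+2}+\frac{\dot\xi_{l+2}-\dot\xi}\la .
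$$
We have $\dot\xi_{l+2}=o(\la\La^{-2})$, by Proposition \ref{block} if $l+2\le k$ and by \eqref{inner} otherwise. This gives the fourth equation.
\end{proof}

\section{Existence of bubble tower solutions}

\subsection{The initial data.}
Let $\epsilon>0$ be small, $\sigma_j=(-1)^j$, $Z=|q|+1$, and
$$
\mu(t)=\epsilon(1+t)^{-3/2},\qquad\nu(t)=\epsilon^{1/2}(1+t)^{-1/4}.
$$
The quantities to be controlled form the vector
$$
w=\big(w^0;\ \gamma_1,\dots,\gamma_N;\ z_2,\dots,z_N\big),\qquad w^0=\frac{(\la_0-1,\ \xi_0,\ \xi_1-q)}{\nu(t)} .
$$
We write $|w|$ for the largest norm of these components. Let $\mathcal P=\{|p|\le\frac18\}\subset\R^{5N+5}$. For $p\in\mathcal P$, define parameters by $w=p$ at $t=0$, by $\ve_j=\epsilon^{51^j}$, and by $\zeta_j=\gamma_j+(1-\gamma_j^2)^{1/2}e_2$.

Let $B_j$ be $B^{\sigma_j}$ with scale $\la_j$ and center $\xi_j$. Let $S_j$ be its singular gauge, reflected if $\sigma_j=+$. Let $\hat B_{j-1}$ be $B_{j-1}$ in the radial gauge about $\xi_j$ that agrees with the standard gauge at $\xi_j$. On the annulus $\la_j/2<r_j<\la_{j-1}/4$ put
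$$
A^p=\big(1-\chi(r_j/\la_j)\big)\hat B_{j-1}+\chi(16r_j/\la_{j-1})\,\zeta_jS_j\bar\zeta_j .
$$
These annuli are disjoint. Near the two ends of the $j$-th one, $A^p$ is gauge equivalent to $B_j$ and to $B_{j-1}$. So the annuli patch with the $B_j$ on the complementary regions. Trivialize the resulting bundle over $\R^4\times\mathcal P$ so that, for large $|x|$, the gauge differs from that of $B_0$ by a map homogeneous of degree zero. Then $A^p$ is continuous in $p$ with values in $C_b^\infty$, and $\partial^nA^p=O(|x|^{-1-n})$.

On the $j$-th annulus, $|\partial^n\hat B_{j-1}|\le C\la_{j-1}^{-2}r_j^{1-n}$ and $|\partial^nS_j|\le C\la_j^2r_j^{-3-n}$. Hence
$$
F_{A^p}=F_{\hat B_{j-1}}+\zeta_jF_{S_j}\bar\zeta_j+E,\qquad|\partial^nE|\le C\ve_j^2r_j^{-2-n},
$$
and $\ve_j^2r_j^{-2}\le C\min(b_{j-1},b_j)$ there. This gives \eqref{I} with $C_1$ independent of $\epsilon$. It also gives $\|G\|_{L^2}+\sup\ell^2G=o(1)$ as $\epsilon\to0$.

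The normalization \eqref{five} changes $\la_j$ and $\xi_j$ by $O(\ve_1^2\la_j)$, and the relative rotations are $\Ad\zeta_j+o(1)$. Thus, with the normalized parameters,
\begin{equation}\label{w0}
w(0)=p+o(1),\qquad\log\ve_j(0)=51^j\log\epsilon+o(1).
\end{equation}
By \eqref{speed} and \eqref{I}, all the inequalities \eqref{T} hold strictly at $t=0$.

For fixed $\epsilon$, the right side of the first line of \eqref{I} is at least $c_\epsilon\langle x\rangle^{-4}$, and that of the second line is at least $c_\epsilon$. So all these properties persist for $A^p+a$, when $a$ is small enough in the norm of Theorem \ref{t2}. Fix such an $a$.

\subsection{A priori estimates.}
Put $\ve_0=\mu(t)$. Let $T(p)$ be the supremum of the times $T$ such that on $[0,T]$ the solution with datum $A^p+a$ satisfies \eqref{five}, \eqref{T}, $|w|\le\frac14$ and
\begin{equation}\label{hier}
\ve_{j+1}\le\ve_j^{50}\qquad(0\le j<N).
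\end{equation}
We work on such an interval. Here $o(1)$ denotes a quantity that tends to zero with $\mu(t)$, uniformly in all other data. By downward induction, Proposition \ref{block} applies to every block, so all $j\ge1$ are controlled.

{\bf Step 1. The outer region}. Let $\Gamma=e^{t\Delta}\langle x\rangle^{-3}$, which is comparable to $(1+t+|x|^2)^{-3/2}$. Put
$$
\Psi_1=\epsilon\big(2-(1+t)^{-1/2}\big)\Gamma,\qquad\Psi_2=\mu^2\chi(r_1)\,r_1^{-7/4}.
$$
Then $\cH\Psi_1-2C_0\Psi_1^2\ge\frac14\mu\Gamma$. The function $\cH\Psi_2-2C_0\Psi_2^2$ is nonnegative for small $r_1$ and for $r_1\ge2$, and is at least $-C\mu^2$ in between. So $\Psi=\Psi_1+\Psi_2$ satisfies $\cH\Psi\ge C_0\Psi^2$.

On $r_1^2=\la_0\la_1$ we have $r_1^2|F|\le C\ve_1^{1/4}\le r_1^2\Psi_2$, by \eqref{hier}. At $t=0$, \eqref{I} gives $|F^-|\le\Psi$ outside this sphere. Therefore
\begin{equation}\label{root}
|F^-|\le C\epsilon(1+t+|x|^2)^{-3/2}+\Psi_2\qquad\text{for }r_1^2\ge\la_0\la_1 .
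\end{equation}
By \eqref{speed} and (F3), $|\dot\la_0|+|\dot\xi_0|\le C\mu$, and $|v|\le C\epsilon|x|^{-4}$ for $|x|\ge K$. Apply Lemma \ref{c2} with $a=K$, $b=\infty$ and $u=(|F^+|/\delta')^{2/3}$, as in the proof of Proposition \ref{block}. We obtain $|F|\le C|x|^{-5/2}$ for $|x|\ge K$.

{\bf Step 2. The shape of the bubbles}. Take any sequence with $\mu\to0$, and rescale at bubble $j$. By Proposition \ref{block} or \eqref{root}, the curvature of sign $-\sigma_j$ tends to zero away from the next bubble. By (F3) and (F4), a subsequence converges to a connection whose curvature has sign $\sigma_j$.

By \eqref{T}, the norm of that curvature is within $\delta$ of $(1+|y|^2)^{-2}$ in $L^2$. So the limit has energy $1$, and it is a BPST connection with scale and center near $(1,0)$. By \eqref{five}, they equal $(1,0)$. Thus every bubble converges, and the $R_j$ are well defined. Together with the decay in the necks and for $|x|\ge K$, this gives
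\begin{equation}\label{Gsmall}
\|G\|_{L^2}+\sup\ell^2G=o(1).
\end{equation}
The other quantities in \eqref{T} are $O(\mu)$.

{\bf Step 3. The parameters}. For $j\ge1$, the times with $t\le\la_j\la_{j-1}$ form an initial interval $I_j$, on which $\int_{I_j}\la_{j-1}^{-2}dt=o(1)$. By Propositions \ref{block} and \ref{red}, the quantities $\log\la_j$, $\log\la_{j-1}$, $\gamma_j$ and $z_{j+1}$ change by $o(1)$ on $I_j$. After $I_j$ we have $t/\la_j^2\ge1/\ve_j$, so \eqref{ode} holds.

Since $|\gamma_j|\le\frac14$, it gives $\dot\la_j/\la_j\le-c\la_{j-1}^{-2}$ after $I_j$. By \eqref{w0}, $\ve_1\le2\epsilon^{51}e^{-ct}\le\frac12\mu^{50}$ for small $\epsilon$. For $j\ge1$, the function $\log(\ve_{j+1}\ve_j^{-50})$ starts from a large negative value, changes by $o(1)$ on $I_{j+1}$, and decreases afterwards. So \eqref{hier} holds strictly.

Finally, $|\dot\la_0|+|\dot\xi_0|+|\dot\xi_1|\le C\mu$ gives
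\begin{equation}\label{wout}
4(1+t)\,\dot w^0=w^0+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{t2}.}
Suppose that $T(p)<\infty$ for every $p\in\mathcal P$. The bounds on the speeds keep $\la_1,\dots,\la_N$ away from zero on bounded intervals. So the solution and its parameters continue beyond $T(p)$. By (F1) they are continuous in $(t,p)$, and so is the last quantity in \eqref{T}. All conditions other than $|w|\le\frac14$ hold strictly, so $|w|=\frac14$ at time $T(p)$.

By \eqref{ode} and \eqref{wout}, the norm of a component of $w$ has positive derivative whenever it lies in $[\frac1{16},\frac14]$, except during its initial interval. During that interval the component moves by $o(1)$. Hence the exit is transversal, and $T(p)$ is continuous in $p$.

The map $p\mapsto w(T(p))$ is thus continuous on $\mathcal P$ and has no zero. If $p\in\partial\mathcal P$, some component starts with norm $\frac18+o(1)$ and never vanishes. So on $\partial\mathcal P$ this map is homotopic without zeros to $p\mapsto w(0)=p+o(1)$, and it has degree one. This is a contradiction.

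Therefore $T(p)=\infty$ for some $p$. By \eqref{hier} and \eqref{Gsmall}, that solution forms a tower. The bound on $w^0$ gives $(\la_0,\xi_0,\xi_1)\to(1,0,q)$. Since $\gamma_j$ and $z_j$ stay in the ball of radius $\frac14$ for all time, for the indices occurring in $w$, the equations \eqref{ode} force them to tend to zero. This proves \eqref{laws}.

By \eqref{root} and (F3), $v$ and its covariant derivatives are $O(\mu)$ for large $t$ on compact subsets of $\R^4\setminus\{q\}$. So $A(t)$ converges there. By Step 2, the limit is gauge equivalent to $B^+$.

It remains to deduce \eqref{rate}. We have $\log\la_1^{-2}\sim8t(1+|q|^2)^{-2}$. For $1\le j<N$, the derivatives of $\ve_j^{-2}$ and of $\log\la_{j+1}^{-2}$ are both comparable to $\la_j^{-2}$. Hence $\log\log\la_{j+1}^{-2}\sim\log\ve_j^{-2}\sim\log\la_j^{-2}$. Since $\|F\|_{L^\infty}$ is comparable to $\la_N^{-2}$, \eqref{rate} follows. \qed

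\section{Classification of bubble towers}\label{s:class}

We prove Theorem \ref{t3}.

{\bf Step 1. Setting (b) holds}. Apply (F2) on $[t_1,t]$ with a cut-off vanishing on $B_{\eta\sqrt t}$. Let $t\to\infty$ and then $t_1\to\infty$. This shows that the energy outside $B_{2\eta\sqrt t}$ tends to zero, for every $\eta>0$. Hence $\la_0=o(\sqrt t)$.

By \eqref{tower}, the ball $B_{c\ell}(x)$ has small energy at time $t$ if $c$ is small and $t$ is large. By (F2) and (F3), $\ell^{2+n}|\nabla^nF|\le C_n$ for $\ell^2\le t/2$. Interpolation with $\|G\|_{L^2}\to0$ gives $\ell^2G\to0$ for $\ell^2\le t/4$.

By (F4) and \eqref{tower}, every bubble converges along every sequence $t\to\infty$, after passing to a subsequence. The implicit function theorem now gives \eqref{five}, after a change of the parameters by $o(\la_j)$. By \eqref{speed}, $\la_j(|\dot\la_j|+|\dot\xi_j|)\to0$.

{\bf Step 2. The inner blocks}. We claim that every block $l+1,\dots,k'$ has one element, that this index is controlled, and that
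\begin{equation}\label{fast}
\ve_{l+1}\le(\la_l/\sqrt t)^{50}\qquad\text{for large }t .
\end{equation}
We argue by induction, starting from the innermost block. The claim for one block gives \eqref{inner} for the next, since $\la_0\le\sqrt t$. So Propositions \ref{block} and \ref{red} apply.

In the time variable $s=\int\beta\La^{-2}dt$, which tends to infinity, \eqref{ode} reads
$$
\frac{d\gamma}{ds}=16\gamma(1-\gamma^2)+o(1),\qquad\frac d{ds}\log\ve_{l+1}=4(4\gamma^2-1)+o(1).
$$
By the first equation, either $\gamma\to0$ or $|\gamma|\to1$. The second alternative contradicts $\ve_{l+1}\to0$. So $\tr R_{l+1}\to-1$ and
\begin{equation}\label{shrink}
\La^2\dot\la/\la=-4\beta+o(1).
\end{equation}
Since $\frac d{ds}\log(\la_l/\sqrt t)\to0$, \eqref{fast} follows. If $l+2\le N$, then $z_{l+2}$ is a bounded solution of $dz_{l+2}/ds=4z_{l+2}+o(1)$. Hence $z_{l+2}\to0$.

Suppose that $k'\ge l+2$, and fix a small $\eta>0$. By Proposition \ref{red}, $|P|\le\eta^2\la_l^{-2}$ on $\{r_{l+1}=\eta\la_{l+1}\}$ for large $t$. As $z_{l+2}\to0$, this sphere encloses the five points of bubble $l+2$. Apply Lemma \ref{c1} inside it, with the index $k'$ and
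$$
\La=\la_l(t),\qquad m=4\eta^2\La^{-2},\qquad\tau=t-t_0=\La^2 .
$$
Here $n\to0$, because the $b_j$ with $j\le l$ have $L^2$ norm $o(1)$ on this ball. We get $|P|\le(8\eta^2+o(1))\La^{-2}$ near the five points. By \eqref{speed} and (F3), $|\dot\la_{l+2}|/\la_{l+2}\le C\eta^2\La^{-2}$.

For small $\eta$, comparison with \eqref{shrink} shows that $\ve_{l+2}$ is eventually increasing. This is impossible. The claim follows, and with it part (2) of the theorem.

{\bf Step 3. The outer bubbles}. Let $k$ be as in Theorem \ref{t3}, and let $P=F^{-\sigma_0}$. Fix a small $\eta>0$. Apply Lemma \ref{c1} with $U=\R^4$, $\La=\sqrt t$, $m=\eta/t$ and $t_0=\tau=t/2$. Its hypotheses hold by \eqref{fast}, and $n\to0$. Since $\eta$ is arbitrary,
\begin{equation}\label{top}
|P|\le o(1/t)+\Phi\qquad\text{outside }\mathcal O .
\end{equation}
By \eqref{speed} and (F3), $\dot\la_j/\la_j=o(1/t)$ for $j\le k$. This proves part (1).

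Suppose finally that $F_{A_0}\in L^p$ with $1\le p<2$. Let $\Psi=\chi(2r_{k+1}/\la_k)\Phi$, now with the variable $\La=\sqrt t$, and let $\Psi=0$ if $k=N$. The computation of \eqref{Phi} gives $\cH\Psi\ge2C_0\Psi^2-h$, where $0\le h\le C\la_kt^{-5/2}$ is supported in a ball of radius $\la_k=t^{o(1)}$.

Let $u=(|P|-\Psi)_+$ outside $\mathcal O$, extended by zero. By \eqref{top}, $\sup u=o(1/t)$. So $\cH u\le o(1/t)\,u+h$ where $u>0$. By (F1), $u\in L^p$ at each time, and Duhamel's inequality gives
$$
\sup u\le t^{o(1)}\big(t^{-2/p}+t^{-3/2}\big).
$$
This is integrable in time. By \eqref{speed} and (F3), so is $(|\dot\la_j|+|\dot\xi_j|)/\la_j$ for $j\le k$. These $\la_j$ therefore have positive limits, which forces $k=0$, and $\xi_0$ converges.

By \eqref{shrink}, $\la_1$ decays exponentially. Since $|\dot\xi_1|\le C\la_1$, the center $\xi_1$ converges as well. After a translation and a dilation, part (2) gives \eqref{laws}. \qed

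\appendix
\section{A computation at the instanton}

Let $r=|x|$. The singular gauge of $B^-$ with scale $\la$ is obtained from the gauge transformation $x/r$:
$$
S_\la=\frac{\la^2\im(x\,d\bar x)}{r^2(\la^2+r^2)},\qquad S=S_1 .
$$
Its radial component vanishes, and $O^-=\mathrm{Id}$ on the positive real axis. For an endomorphism $M$ of $\im\mathbb H$, put
$$
\omega_M(X,Y)=2M\im(X\bar Y),\qquad\mathbf m=\sum_{a=2}^4e_a\times Me_a,\qquad h=\frac{r^2}{1+r^2}.
$$

\begin{lemma}\label{comp}
One has $\Delta_S(h\omega_M)=0$ and
$$
2\nabla_k(h\omega_M)_{kl}\,dx_l=\frac d{d\tau}\Big|_{\tau=0}e^{4\tau h\mathbf m}\cdot S_{1+4\tau\tr M}.
$$
If $M=\beta\Ad\bar\zeta$ and $\gamma$ is the real part of $\zeta$, then $\tr M=\beta(4\gamma^2-1)$ and $\mathbf m=-4\beta\gamma\im\zeta$.
\end{lemma}

\begin{proof}
We use $[X,Y]=2X\times Y$ and $x_kS_k=\partial_kS_k=0$. For constant $X\in\im\mathbb H$,
$$
\Delta_S(hX)=\Big(\Delta h-\frac{8h}{r^2(1+r^2)^2}\Big)X=0,
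$$
because $\Delta h=8(1+r^2)^{-3}$. This gives the first assertion.

Fix a vector $Y$ and write $x\bar Y=w_0+w$, with $w_0$ real and $w$ imaginary. Summing over the orthonormal basis $\bar e_ax/r$, $a=1,\dots,4$, we get
$$
\nabla_k(h\omega_M)_{kl}Y_l=\frac4{(1+r^2)^2}\Big(Mw-\sum_{a=2}^4e_a\times M(w_0e_a+e_a\times w)\Big).
$$
Now $\sum_ae_a\times M(e_a\times w)=M^Tw-(\tr M)w$ and $(M-M^T)w=\mathbf m\times w$. So the bracket equals $(\tr M)w+\mathbf m\times w-w_0\mathbf m$. On the other hand,
$$
\partial_\la S_\la|_{\la=1}(Y)=\frac{2w}{(1+r^2)^2},\qquad D_S(h\mathbf m)(Y)=\frac{2(w_0\mathbf m-\mathbf m\times w)}{(1+r^2)^2}.
$$
The derivative of the curve in the statement is $4(\tr M)\,\partial_\la S_\la-4D_S(h\mathbf m)$. This proves the second assertion.

The last one follows from
$$
(\Ad\bar\zeta)w=(2\gamma^2-1)w+2\langle\im\zeta,w\rangle\im\zeta-2\gamma\im\zeta\times w,
$$
where $\langle\cdot,\cdot\rangle$ is the Euclidean inner product.
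\end{proof}

\end{document}
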